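\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[A half-space theorem for overdetermined problems]{A half-space theorem for overdetermined elliptic problems in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be locally Lipschitz and let $\Omega\subset\R^3$ be a domain in which $\Delta u+f(u)=0$ has a bounded positive solution with zero Dirichlet data and constant Neumann data. We prove that if $\Omega$ is contained in a half-space, then either it is a half-space, or it is radially symmetric about a plane, a line or a point, and stays at bounded distance from it. Nothing is assumed on the topology or the curvature of $\partial\Omega$. As a consequence, the convex hull of every such domain is either $\R^3$ or one of the domains listed by Berestycki, Caffarelli and Nirenberg in their 1997 conjecture. For nonlinearities of Allen-Cahn type we obtain the same results for the complement of $\Omega$.
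\end{abstract}

\maketitle

\section{Introduction}

Let $f:[0,+\infty)\to\R$ be locally Lipschitz and let $c\geq 0$. We study the domains $\Omega\subsetneq\R^n$ that carry a bounded solution of
\begin{equation}\label{pb}
\left\{\begin{array}{ll}
\Delta u+f(u)=0 & \mbox{in } \Omega,\\
u>0 & \mbox{in } \Omega,\\
u=0 & \mbox{on } \partial\Omega,\\
\frac{\partial u}{\partial\nu}=c & \mbox{on } \partial\Omega,
\end{array}\right.
\end{equation}
where $\nu$ is the inner unit normal. Following \cite{RS}, they are called \emph{$f$-extremal domains}. By Serrin's theorem \cite{Se}, the bounded ones are balls. The unbounded ones appear as blow-up limits in free boundary problems, and this led Berestycki, Caffarelli and Nirenberg \cite{BCN} to propose a complete list.

\medskip

{\bf Conjecture BCN.} An $f$-extremal domain with connected complement is a half-space, a product $\R^{n-k}\times B^k$ with $B^k$ a ball of $\R^k$, $1\le k\le n$, or the complement of one of these sets.

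\medskip

Ros, Ruiz and Sicbaldi \cite{RRS} proved the conjecture in the plane when $\partial\Omega$ is unbounded and $c>0$. In general it is false. There are periodic perturbations of cylinders \cite{Si,FMW}, domains modelled on catenoids and Delaunay surfaces \cite{DPW}, and nonradial exterior domains \cite{RRS2}. The question is therefore what remains true of it. We show that in $\R^3$ the list is correct for the \emph{convex hull} of $\Omega$, for every $f$ and every topology, unless this hull is the whole space.

\medskip

The examples above reflect a close analogy with surfaces of constant mean curvature, for which confinement is a basic source of rigidity. A properly immersed minimal surface in a half-space of $\R^3$ is a plane \cite{HM}, and a properly embedded constant mean curvature surface in a solid cylinder is rotational \cite{KKS}. See also \cite{RRo} for surfaces in a slab and \cite{HLSWW} for the Allen-Cahn equation.

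For problem \eqref{pb}, Ros and Sicbaldi \cite{RS} proved two results of this kind. A planar $f$-extremal domain contained in a half-plane is a disc, an epigraph or a symmetric band, and an $f$-extremal domain contained in $\R\times B^{n-1}$ is rotational. The first of these is the starting point of the recent classification of bands for constant $f$ \cite{HaM}. Both rely on the tilted moving planes of \cite{KKS}, a method that needs the planes to cut off bounded pieces, and so does not apply to a domain that spreads over a slab of $\R^3$. Apart from the cylindrically bounded case, the symmetry results known to us for general classes of unbounded domains in dimension $n\ge3$ assume a special shape, namely an epigraph \cite{BCN,FV,WW,BF} or an exterior domain \cite{Re,AB}, or else monotonicity or finite Morse index of the solution.

\medskip

Throughout the paper $\Omega$ is connected and locally of class $C^{1,\alpha}$, and $u\in C^2(\Omega)\cap C^1(\overline\Omega)$ is a bounded solution of \eqref{pb}. Let $E$ be either $\Omega$ or $\R^n\setminus\overline\Omega$. We say that $E$ is \emph{$k$-radial} if, after a rigid motion,
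\[
E=\{(x',x'')\in\R^{n-k}\times\R^k:\ |x''|<\varphi(x')\}
\]
for a bounded function $\varphi\geq0$, and $u$ depends only on $x'$ and $|x''|$ and is strictly monotone in $|x''|$. Thus a $1$-radial set is a symmetric bigraph in a slab, and an $n$-radial set is a ball. Our main result is:

\begin{theorem}\label{T1}
Let $\Omega\subset\R^3$ be an $f$-extremal domain contained in a half-space. Then one of the following holds:
\begin{enumerate}
\item[i)] $\Omega$ is a half-space and $u$ depends on one variable;
\item[ii)] for some $k\in\{1,2,3\}$, $\Omega$ is $k$-radial and its convex hull is $\R^{3-k}\times B^k$.
\end{enumerate}
\end{theorem}

The second half of Conjecture BCN concerns complements. Here the examples of \cite{RRS2} show that some hypothesis on $f$ is needed. We say that $f$ is \emph{of Allen-Cahn type} if there are $0<\delta<\mu$ such that $f>0$ in $(0,\mu)$, $f<0$ in $(\mu,+\infty)$, $f(s)\geq\delta s$ in $[0,\delta]$, and $f$ is nonincreasing in $[\mu-\delta,\mu]$. This is the class of \cite{BCN}, except that we ask for a strict sign beyond $\mu$. The model is $f(u)=u-u^3$.

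\begin{theorem}\label{T2}
Let $f$ be of Allen-Cahn type, and let $\Omega\subset\R^3$ be an $f$-extremal domain that contains a half-space. Then the alternative of Theorem \ref{T1} holds with $\R^3\setminus\overline\Omega$ in place of $\Omega$.
\end{theorem}

The complement may have any number of components. Since a convex set other than $\R^3$ lies in a half-space, we get a statement with no geometric hypothesis.

\begin{corollary}\label{C}
The convex hull of an $f$-extremal domain $\Omega\subset\R^3$ is a ball, a round cylinder, a slab, a half-space or $\R^3$. If $f$ is of Allen-Cahn type, the same is true of the convex hull of $\R^3\setminus\overline\Omega$.
\end{corollary}

In particular Conjecture BCN holds for convex domains of $\R^3$, for every $f$. In higher dimension we can allow two unbounded directions, against none in \cite{Se} and one in \cite{RS}.

\begin{theorem}\label{T3}
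Let $n\geq3$. An $f$-extremal domain contained in $\R^2\times B^{n-2}$ is $(n-2)$-radial.
\end{theorem}

For $k=1,2$ the profile $\varphi$ in Theorem \ref{T1} need not be constant \cite{Si,FMW}, and the hull $\R^3$ does occur \cite{DPW}. We do not decide whether Theorems \ref{T1} and \ref{T2} hold for $n\geq4$. Our proof uses the parabolicity of $\R^2$, and the theorem of \cite{HM} is false in those dimensions.

\medskip

The proof replaces moving planes by an integral estimate. Each vertical line meets a superlevel set of $u$ in a union of intervals, and we regard the height of the midpoint of each interval as the unknown. Section \ref{s:pre} collects some preliminaries. In Section \ref{s:mid} we prove an inequality for these midpoints that is valid for arbitrary functions. In Section \ref{s:dich} we combine it with \eqref{pb} to get a Caccioppoli inequality. Logarithmic cutoffs then force the midpoints to be locally constant, so that $u$ is either symmetric or monotone. Section \ref{s:mon} shows that a monotone solution depends on one variable, and Section \ref{s:end} completes the proofs.

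Midpoints of chords already appear in the Alexandrov function of \cite{KKS}. Translating each interval with a speed that depends on its midpoint is Brock's continuous Steiner symmetrization \cite{Br1,Br2}. It has been applied to overdetermined problems in bounded domains \cite{BH,CWZ} and to planar Euler flows of finite energy \cite{DER}. What we add is an explicit lower bound for the rate at which it decreases the energy, strong enough to absorb a cutoff function. This is what allows us to treat solutions of infinite energy. Section \ref{s:mon} follows the scheme of \cite{BCN2,AC,AAC}; under further hypotheses its conclusion is contained in \cite{FV,WW,BF}.

\section{Preliminary tools}\label{s:pre}

We write $x=(y,t)\in\R^{n-1}\times\R$, denote partial derivatives by subscripts, and set $F(s)=\int_0^sf$. The function $u$ is extended by $0$ outside $\Omega$.

\subsection{Regularity and a gradient bound}

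If $c>0$, then $\partial\Omega$ is of class $C^{2,\alpha}$ and $u$ is locally $C^{2,\alpha}$ up to the boundary; see \cite{Vo} or \cite[Lemma 2.1]{RRS}. If $c=0$, then $u\in C^1(\R^n)$ has bounded Laplacian, so $u\in H^2_{loc}(\R^n)$. In both cases the derivatives of $u$ lie in $W^{2,p}_{loc}(\Omega)$ for all $p<\infty$ and solve
\begin{equation}\label{lin}
\Delta u_i+f'(u)\,u_i=0\quad\mbox{in }\Omega,
\end{equation}
where $f'$ is a locally bounded Borel representative of the derivative of $f$. The next lemma is known (see \cite{RSW}); we include the short proof.

\begin{lemma}\label{grad}
There is $L>0$ such that $|\nabla u|\leq L$ in $\Omega$.
\end{lemma}

\begin{proof}
Let $\Lambda=\sup|f(u)|$, $x\in\Omega$ and $d=\dist(x,\partial\Omega)$. By interior estimates we may assume $d<1$. Let $g\geq0$ be the harmonic function in $B_d(x)$ with the boundary values of $u$, and let $r$ be the distance to $x$. The maximum principle and Harnack's inequality give
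\[
|u-g|\leq\frac{\Lambda}{2n}(d^2-r^2),\qquad g\geq 2^{1-n}g(x)\,\frac{d-r}{d}.
\]
Taking the radial derivative at a point of $\partial B_d(x)\cap\partial\Omega$ we find $c\geq2^{1-n}g(x)/d-\Lambda d/n$. Hence $g(x)\leq Cd$, and $|\nabla u(x)|\leq n\,g(x)/d+C\Lambda d\leq C$.
\end{proof}

\subsection{Nonlinearities of Allen-Cahn type}

The following facts are proved as in \cite{BCN}.

\begin{lemma}\label{AC}
If $f$ is of Allen-Cahn type, then $u<\mu$, and $u(x)\to\mu$ uniformly as $\dist(x,\R^n\setminus\Omega)\to\infty$. Moreover $|\nabla u|\leq C(\mu-u)$ in $\{u\geq\mu/2\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{grad}, a maximizing sequence for $u$ stays away from $\partial\Omega$. The corresponding translates of $u$ subconverge to a local solution with an interior maximum. So $f(\sup u)\geq0$, that is, $u\leq\mu$. The strong maximum principle gives $u<\mu$. The gradient bound follows from $|\Delta(\mu-u)|\leq C(\mu-u)$, Harnack's inequality and interior estimates, in balls of radius $\mu/(2L)$.

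Fix $R$ such that the first Dirichlet eigenvalue of $B_R$ is less than $\delta$. Let $\overline{B_R(x)}\subset\Omega$, and let $\psi$ be the first eigenfunction of this ball with $\psi(x)=1$. For $0<\varepsilon\leq\delta$ the function $\varepsilon\psi$ is a strict subsolution, so it cannot touch $u$ from below. Hence $u(x)\geq\delta$, and the lower limit $\ell$ of $u$ far from the boundary is positive. A limit of translates of $u$ attains $\ell$ as its minimum. So $f(\ell)\leq0$ and $\ell=\mu$.
\end{proof}

\subsection{A common setting}

We treat two cases at the same time. In each we define a function $v$, a constant $\mu$ and a potential $W$.

\begin{enumerate}
\item[(A)] $\Omega\subset\{t>0\}$. We set $v=u$, $\mu=1+\sup u$, and
\[
W(0)=0,\qquad W(s)=\tfrac{c^2}{2}-F(s)\quad\mbox{for }s>0.
\]
\item[(B)] $f$ is of Allen-Cahn type and $\{t\leq0\}\subset\Omega$. We set $v=\mu-u$, and
\[
W(s)=F(\mu)-F(\mu-s)\quad\mbox{for }0\leq s<\mu,\qquad W(\mu)=F(\mu)-\tfrac{c^2}2.
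\]
\end{enumerate}
In both cases $v:\R^n\to[0,\mu]$ is $L$-Lipschitz, $\Omega=\{0<v<\mu\}$, $\Delta v=W'(v)$ in $\Omega$, and
\begin{equation}\label{decay}
v(y,t)\to0\quad\mbox{as }t\to-\infty,\mbox{ uniformly in }y.
\end{equation}
Let $\lambda_0=0$ in case (A). In case (B), fix $\lambda_0\leq0$ such that $v<\delta$ in $\{t\leq\lambda_0\}$.

\begin{lemma}\label{start}
The function $v$ is nondecreasing in $t$ for $t\leq\lambda_0$. For $s>0$, every bounded component of $\{t: v(y,t)>s\}$ has its midpoint in $[\lambda_0,+\infty)$.
\end{lemma}

\begin{proof}
Only case (B) needs a proof. For $\lambda\leq\lambda_0$ set $v^\lambda(y,t)=v(y,2\lambda-t)$. At a point of $\{t<\lambda\}$ where $v>v^\lambda$, both values lie in $(0,\delta)$, and so
\[
\Delta(v-v^\lambda)=f(\mu-v)-f(\mu-v^\lambda)\geq0.
\]
Thus $(v-v^\lambda)_+$ is a bounded subharmonic function in a half-space which vanishes on the boundary. Therefore $v\leq v^\lambda$ in $\{t<\lambda\}$, which gives the monotonicity.

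Suppose that a component $(a,b)$ has midpoint $m<\lambda_0$. Choose $\lambda$ with $m<\lambda<\min\{\lambda_0,b\}$. Then $2\lambda-b\in(a,\lambda)$, and we reach the contradiction $s<v(y,2\lambda-b)\leq v(y,b)=s$.
\end{proof}

In particular, for all $y$ and all $K>\lambda_0$,
\begin{equation}\label{line}
\int_{-\infty}^Kv_t^2(y,t)\,dt\leq L\mu+L^2(K-\lambda_0).
\end{equation}

\subsection{The stress tensor and logarithmic cutoffs}

The bounded tensor
\[
T=\nabla v\otimes\nabla v-\left(\tfrac12|\nabla v|^2+W(v)\right)\mathrm{Id}
\]
is divergence free in $\R^n$, in the sense of distributions. Indeed, its divergence in $\Omega$ is $(\Delta v-W'(v))\nabla v=0$, and it is constant outside $\overline\Omega$. Moreover $T\nu$ has no jump across $\partial\Omega$, because $W(v)$ increases by $c^2/2$ on entering $\Omega$.

In any Euclidean space, let $\eta_R$ be equal to $1$ for $|x|\leq\sqrt R$, to $2-2\log|x|/\log R$ for $\sqrt R\leq|x|\leq R$, and to $0$ elsewhere. If a measure $\omega$ satisfies $\omega(B_r)\leq Cr^2$ for all $r\geq1$, summation over dyadic annuli gives
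\begin{equation}\label{log}
\int|\nabla\eta_R|^2\,d\omega\leq\frac{C'}{\log R}\qquad\mbox{for } R\geq4.
\end{equation}

\section{An inequality for the midpoints of chords}\label{s:mid}

Let $w\geq0$ be continuous in $\R^n$. A \emph{chord} of $w$ over $y$ at level $s>0$ is a bounded component $I=(a,b)$ of $\{t:w(y,t)>s\}$ such that $w$ is $C^1$ near $(y,a)$ and $(y,b)$, and $w_t(y,a)>0>w_t(y,b)$. To a chord we attach its midpoint $m=(a+b)/2$, the vectors $P=(P',P_n)$ and $Q=(Q',Q_n)$ defined by
\[
\nabla w(y,a)=(P',P_n),\qquad\nabla w(y,b)=(Q',-Q_n),
\]
and the number
\[
\cE=\frac14\left(\frac1{P_n}+\frac1{Q_n}\right)|P-Q|^2.
\]
So $\cE=0$ exactly when the gradients at the two endpoints are mirror images. By the implicit function theorem, chords persist under small changes of $(y,s)$, and
\begin{equation}\label{ift}
\nabla_{(y,s)}\,a=\frac{(-P',1)}{P_n},\qquad\nabla_{(y,s)}\,b=\frac{(Q',-1)}{Q_n}.
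\end{equation}
We integrate functions $G$ of the chord against the measure $\pi_w$ defined by
\[
\int G\,d\pi_w=\int_{\R^{n-1}}\int_0^\infty\sum_IG\;ds\,dy,
\]
where $I$ runs over the chords over $y$ at level $s$. Our aim in this section is to prove:

\begin{proposition}\label{key}
Let $w\in C^2_c(\R^n)$ be nonnegative, let $\phi\in C^1(\R)$ be nonincreasing, and let $\eta=\eta(y)$ be Lipschitz. Then
\[
\int\eta^2|\phi'(m)|\,\cE\,d\pi_w\leq\int\phi(m)\Big[\eta^2\big(\Delta w(y,b)-\Delta w(y,a)\big)+(Q'-P')\cdot\nabla\eta^2\Big]\,d\pi_w .
\]
\end{proposition}

The right-hand side is finite, since $\pi_w$ has total mass $\frac12\int|w_t|$. The midpoint jumps when two chords merge, so we cannot simply integrate by parts. We use difference quotients instead, together with an exact identity in one variable.

Let $p\in C^1_c(\R)$ be nonnegative. By Sard's theorem, for almost every $s>0$ the set $\{p>s\}$ is a finite union of chords. Hence almost every $t$ with $p'(t)\neq0$ is an endpoint of exactly one chord, whose midpoint we call $m_p(t)$. Define
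\[
Ap=\phi(m_p)\,p',
\]
with $Ap=0$ where $p'=0$. The change of variables $s=p(t)$ gives, for every bounded Borel function $g$,
\begin{equation}\label{cv}
\int_\R g\,Ap\,dt=\int_0^\infty\sum_I\phi(m_I)\big(g(a_I)-g(b_I)\big)\,ds .
\end{equation}
We call two intervals \emph{linked} if each contains exactly one endpoint of the other. The next lemma is an infinitesimal form of the fact that continuous symmetrization contracts $L^2$ distances \cite{Br2}.

\begin{lemma}\label{1d}
If $p,q\in C^1_c(\R)$ are nonnegative, then
\[
\int_\R(Ap-Aq)(p-q)\,dt=\int_0^\infty\!\!\int_0^\infty\sum_{I,J\ \mathrm{linked}}|\phi(m_I)-\phi(m_J)|\,ds\,d\sigma,
\]
where $I$ runs over the chords of $p$ at level $s$, and $J$ over the chords of $q$ at level $\sigma$.
\end{lemma}

\begin{proof}
By \eqref{cv}, $\int p\,Ap=\int q\,Aq=0$. Put $\epsilon(I,J)=\chi_J(a_I)-\chi_J(b_I)$. Inserting $q=\int_0^\infty\sum_J\chi_J\,d\sigma$ in \eqref{cv}, we get
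\[
\int_\R q\,Ap\,dt=\iint\sum_{I,J}\phi(m_I)\,\epsilon(I,J)\,ds\,d\sigma .
\]
This converges absolutely, because $\iint\sum|\epsilon(I,J)|\leq\|q\|_\infty\|p'\|_{L^1}$. The same formula holds with $p$ and $q$ exchanged.

For almost every $(s,\sigma)$, the intervals $I$ and $J$ have no endpoint in common. In that case $\epsilon(I,J)=1$ if $a_J<a_I<b_J<b_I$, $\epsilon(I,J)=-1$ if $a_I<a_J<b_I<b_J$, and $\epsilon(I,J)=0$ if they are not linked. In particular $\epsilon(J,I)=-\epsilon(I,J)$, and so
\[
\int_\R(Ap-Aq)(p-q)\,dt=\iint\sum_{I,J}\epsilon(I,J)\big(\phi(m_J)-\phi(m_I)\big)\,ds\,d\sigma .
\]
For linked intervals $\epsilon(I,J)$ is the sign of $m_I-m_J$. Since $\phi$ is nonincreasing, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $V(y,\cdot)=A\big(w(y,\cdot)\big)$. This function is bounded and has compact support. It is measurable, since the endpoints of chords form an open set on which the midpoint is continuous. Fix $i\in\{1,\dots,n\}$, and for $h>0$ write $D_hg=(g(\cdot+he_i)-g)/h$.

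\medskip

{\bf Step 1: summation by parts.} Since $w\in C^2_c$,
\[
\int D_h(\eta^2V)\,D_hw=-\int\eta^2V\,\frac{w(\cdot+he_i)-2w+w(\cdot-he_i)}{h^2}\longrightarrow-\int\eta^2V\,w_{ii}.
\]
We have $D_h(\eta^2V)=\eta^2D_hV+V(\cdot+he_i)\,D_h\eta^2$, and translations are continuous in $L^1$. Hence
\begin{equation}\label{s1}
\lim_{h\to0}\int\eta^2D_hV\,D_hw=-\int V\big(\eta^2w_{ii}+w_i\,\partial_i\eta^2\big).
\end{equation}
By \eqref{cv}, the sum over $i$ of the right-hand sides of \eqref{s1} is the right-hand side in the statement. It remains to bound the left-hand sides from below.

\medskip

{\bf Step 2: the contribution of linked chords.} For each $y$ let $p(t)=w(y,t)$ and $q(t)=w((y,t)+he_i)$, and set
\[
S_h=\frac1{h^2}\int\eta^2\int_\R(Ap-Aq)(p-q)\,dt\,dy .
\]
We apply Lemma \ref{1d} and substitute $\sigma=s+h\theta$. Fix a chord $I=(a,b)$ over $y$ at level $s$, and a number $\theta$ strictly between $\alpha=w_i(y,a)$ and $\beta=w_i(y,b)$. For small $h$, the function $q$ has a chord $J$ at level $s+h\theta$ with endpoints
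\[
a+h\,\frac{\theta-\alpha}{P_n}+o(h),\qquad b+h\,\frac{\beta-\theta}{Q_n}+o(h).
\]
Both endpoints move in the same direction, so $I$ and $J$ are linked, and
\[
\frac{|\phi(m_I)-\phi(m_J)|}{h}\longrightarrow\frac{|\phi'(m_I)|}2\left(\frac{|\theta-\alpha|}{P_n}+\frac{|\beta-\theta|}{Q_n}\right).
\]
We discard all other pairs, use Fatou's lemma and integrate in $\theta$. This gives
\begin{equation}\label{s2}
\liminf_{h\to0}S_h\geq\frac14\int\eta^2|\phi'(m)|\left(\frac1{P_n}+\frac1{Q_n}\right)\big(w_i(y,a)-w_i(y,b)\big)^2\,d\pi_w .
\end{equation}

\medskip

{\bf Step 3: conclusion.} If $i<n$, then $\int\eta^2D_hV\,D_hw=S_h$, and the last factor in \eqref{s2} is $(P_i-Q_i)^2$.

If $i=n$, that factor is $(P_n+Q_n)^2$. In this case $V(y,t+h)=\phi(m_q(t)+h)\,q'(t)$, and therefore
\[
\int\eta^2D_hV\,D_hw-S_h=\iint\eta^2\,\frac{\phi(m_q+h)-\phi(m_q)}{h}\;q'\;\frac{q-p}h\,dt\,dy .
\]
After the shift $t\mapsto t-h$, dominated convergence shows that this tends to
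\[
\iint\eta^2\phi'(m_p)\,w_t^2\,dt\,dy=-\int\eta^2|\phi'(m)|\,(P_n+Q_n)\,d\pi_w .
\]
Finally,
\[
\frac14\left(\frac1{P_n}+\frac1{Q_n}\right)(P_n+Q_n)^2-(P_n+Q_n)=\frac14\left(\frac1{P_n}+\frac1{Q_n}\right)(P_n-Q_n)^2 .
\]
Adding over $i$, we obtain the proposition.
\end{proof}

\section{The solution is either symmetric or monotone}\label{s:dich}

We now return to problem \eqref{pb}. The dimension enters this section only through a growth condition, which by \eqref{line} always holds when $n\leq3$.

\begin{proposition}\label{dich}
In case {\rm(A)} or {\rm(B)}, assume that for every $K$ there is $C_K$ such that
\begin{equation}\label{growth}
\int_{\{|y|<R,\ t<K\}}v_t^2\leq C_KR^2\qquad\mbox{for all }R\geq1.
\end{equation}
Then there is $\lambda\in\R\cup\{+\infty\}$ such that $v_t>0$ in $\Omega\cap\{t<\lambda\}$. If $\lambda$ is finite, then $v(y,t)=v(y,2\lambda-t)$ in $\R^n$.
\end{proposition}

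The proof rests on the following Caccioppoli inequality for the chords of $v$.

\begin{lemma}\label{cacc}
Let $K>\lambda_0$, and let $\eta=\eta(y)$ be Lipschitz with compact support. In case {\rm(A)} or {\rm(B)},
\[
\int\eta^2\,(K-m)_+\,\cE\,d\pi_v\leq4(K-\lambda_0)^3\int_{\{t<K\}}v_t^2\,|\nabla\eta|^2 .
\]
\end{lemma}

\begin{proof}
Take $\phi(m)=(K-m)_+^2$. Only chords with $m<K$ play a role, and by Lemma \ref{start} they satisfy $m\geq\lambda_0$.

\medskip

{\bf Step 1: truncation.} For small $\varepsilon>0$ let $\gamma:\R\to[0,1]$ be smooth, positive exactly in $(\varepsilon,\mu-\varepsilon)$, equal to $1$ in $[2\varepsilon,\mu-2\varepsilon]$, and monotone in each of the two remaining intervals. Let $\Gamma(s)=\int_0^s\gamma$. Then $\Gamma(v)\in C^2(\R^n)$, because it is locally constant near $\partial\Omega$. By \eqref{decay} it vanishes in $\{t\leq-\tau\}$ for some large $\tau$. Let $w$ be the product of $\Gamma(v)$ with a nonnegative function of $C_c^\infty(\R^n)$ that equals $1$ near $\supp\eta\times[-\tau,2K+\tau]$.

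A chord of $w$ or of $\Gamma(v)$ with $m<K$ has $a>-\tau$, hence $b<2K+\tau$. So, over $\supp\eta$, the chords of $w$ with $m<K$ are the chords of $v$ with $m<K$ and level $s\in(\varepsilon,\mu-\varepsilon)$. In passing from $v$ to $w$, each of $P$, $Q$, $\cE$ and $d\pi$ is multiplied by $\gamma(s)$. At the endpoints,
\[
\Delta w=\gamma(s)W'(s)+\gamma'(s)|\nabla v|^2,
\]
and the first term is the same at $a$ and at $b$. Proposition \ref{key} therefore gives
\begin{equation}\label{tr}
\int\eta^2\gamma^2|\phi'|\,\cE\,d\pi_v\leq\int\gamma^2\phi\,(Q'-P')\cdot\nabla\eta^2\,d\pi_v+\mathcal R_\varepsilon,
\end{equation}
where all terms are finite and
\[
\mathcal R_\varepsilon=\int\eta^2\phi\,\gamma\gamma'\,\big(|Q|^2-|P|^2\big)\,d\pi_v .
\]

\medskip

{\bf Step 2: $\mathcal R_\varepsilon\to0$ as $\varepsilon\to0$.} Here we use the Neumann condition. Consider first the levels next to $\partial\Omega$, at which $\varepsilon<u<2\varepsilon$. In both cases the chords at these levels have $a\geq\lambda_0$, so their endpoints lie in the fixed compact set $\mathcal K=\supp\eta\times[\lambda_0,2K-\lambda_0]$. On these levels write $\gamma^2/2=\rho(u)$, and extend $\rho$ by $0$ below $\varepsilon$ and by $1/2$ above $2\varepsilon$. Since $|Q|^2-|P|^2=(|Q|^2-c^2)-(|P|^2-c^2)$, the contribution of these levels is at most
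\[
C\int_{\mathcal K}\rho'(u)\,\big||\nabla u|^2-c^2\big|\,|\nabla u|\leq o(1)\int_{\mathcal K}\rho'(u)\,|\nabla u|^2 .
\]
The inequality holds both for $c>0$ and for $c=0$, because $|\nabla u|\to c$ uniformly in $\mathcal K\cap\{0<u<2\varepsilon\}$. The last integral is bounded independently of $\varepsilon$. Indeed, if $\zeta\in C_c^\infty(\R^n)$ is nonnegative and equal to $1$ on $\mathcal K$, testing the equation with $\zeta\rho(u)$ gives
\[
\int\zeta\rho'(u)|\nabla u|^2=\int\rho(u)\big(\zeta f(u)-\nabla u\cdot\nabla\zeta\big)\leq C.
\]

In case (A) there are no other levels with $\gamma'\neq0$. In case (B) there remain the levels $\varepsilon<v<2\varepsilon$. Now $v$ has a positive minimum on $\supp\eta\times[\lambda_0,K]$, so for small $\varepsilon$ the chords in question have $a<\lambda_0$. By Lemma \ref{start} there is at most one such chord for each $(y,s)$. By Lemma \ref{AC} it satisfies $|P|+|Q|\leq C\varepsilon$. So these levels contribute $O(\varepsilon^2)$.

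\medskip

{\bf Step 3: conclusion.} Since $\cE\geq|P-Q|^2/(4P_n)$, Young's inequality gives, for $m<K$,
\[
\phi\,(Q'-P')\cdot\nabla\eta^2\leq\frac12\,\eta^2|\phi'|\,\cE+8\,\frac{\phi^2}{|\phi'|}\,P_n|\nabla\eta|^2 .
\]
Here $|\phi'|=2(K-m)$ and $\phi^2/|\phi'|\leq\frac12(K-\lambda_0)^3$. Also $m<K$ implies $a<K$, so that
\[
\int_{\{m<K\}}P_n|\nabla\eta|^2\,d\pi_v\leq\int_{\{t<K\}}v_t^2\,|\nabla\eta|^2 .
\]
We insert these bounds in \eqref{tr}, absorb the term containing $\cE$, and let $\varepsilon\to0$ by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dich}]
Take $\eta=\eta_R$ in Lemma \ref{cacc}. By \eqref{growth} and \eqref{log}, the right-hand side tends to $0$ as $R\to\infty$. As $K$ is arbitrary, $\cE=0$ almost everywhere for $\pi_v$. Chords persist and $\cE$ is continuous, so $P=Q$ for every chord of $v$. By \eqref{ift}, the midpoint is then locally constant as a function of $(y,s)$.

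Suppose that $v$ has a chord, with midpoint $\lambda$. Then $u$ agrees with its reflection $u^\lambda(y,t)=u(y,2\lambda-t)$ near an endpoint of this chord. Let $U$ be the component of $\{u>0\}\cap\{u^\lambda>0\}$ containing that endpoint. In $U$ we have $|\Delta(u-u^\lambda)|\leq C|u-u^\lambda|$, so $u=u^\lambda$ there by unique continuation. At a point of $\partial U$ one of the two functions vanishes, hence both do. Since $\Omega$ is connected, $U=\Omega$, and likewise $U$ is the reflection of $\Omega$. Thus $u=u^\lambda$ in $\R^n$.

Two different planes of symmetry would make $v$ periodic in $t$, contrary to \eqref{decay}. So all chords have the same midpoint $\lambda$. If there are no chords, we set $\lambda=+\infty$.

Suppose that $v_t(y,t_0)<0$ at a point of $\Omega$ with $t_0<\lambda$. By Sard's theorem we may move $t_0$ slightly so that $v(y,t_0)$ is a regular value of $v(y,\cdot)$. By \eqref{decay}, $t_0$ is then the upper endpoint of a chord. Its midpoint is less than $\lambda$, a contradiction. Hence $v_t\geq0$ in $\Omega\cap\{t<\lambda\}$.

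If $v_t$ vanished at a point of this set, then \eqref{lin}, the strong maximum principle and unique continuation would give $v_t\equiv0$ in $\Omega$. This again contradicts \eqref{decay}.
\end{proof}

\section{A monotone solution depends on one variable}\label{s:mon}

It remains to analyze the alternative $\lambda=+\infty$ in dimension three.

\begin{proposition}\label{mon}
Let $n=3$. In case {\rm(A)} or {\rm(B)}, if $v_t>0$ in $\Omega$, then $\Omega$ is a half-space and $u$ depends only on $t$.
\end{proposition}

Under this hypothesis $v$ is nondecreasing in $t$ in all of $\R^3$, so $\int_\R|v_t|\,dt\leq\mu$ on each vertical line. We set $\sigma_i=v_i/v_t$ in $\Omega$, for $i=1,2$.

\begin{lemma}\label{stab}
For every Lipschitz function $\zeta$ with compact support in $\R^3$,
\[
\int_\Omega v_t^2\,|\nabla(\zeta\sigma_i)|^2\leq\int_\Omega v_i^2\,|\nabla\zeta|^2 .
\]
\end{lemma}

\begin{proof}
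Let $c>0$; we argue as in \cite[Section 4]{RRS}. On $\partial\Omega$ the vector $\nabla v$ is normal and has constant length, so $D^2v\,\nu=v_{\nu\nu}\,\nu$. If $v_t$ vanished at a boundary point, then $\nu_3=0$ there, and $\partial_\nu v_t=v_{\nu\nu}\nu_3=0$ would contradict Hopf's lemma. Hence $\sigma_i\in C^1(\overline\Omega)$.

The field $Y=v_t^2\nabla\sigma_i=v_t\nabla v_i-v_i\nabla v_t$ is divergence free by \eqref{lin}. On $\partial\Omega$ it satisfies $Y\cdot\nu=v_{\nu\nu}(v_t\nu_i-v_i\nu_3)=0$. It is now enough to integrate the identity
\[
v_t^2|\nabla(\zeta\sigma_i)|^2=v_i^2|\nabla\zeta|^2+Y\cdot\nabla(\zeta^2\sigma_i).
\]

Let $c=0$. Since $v_t$ is a positive solution of \eqref{lin}, Picone's inequality
\[
\int_\Omega v_t^2|\nabla(\psi/v_t)|^2\leq\int_\Omega|\nabla\psi|^2-f'(u)\psi^2
\]
holds for $\psi\in C_c^\infty(\Omega)$, and by lower semicontinuity for $\psi\in H^1_0(\Omega)$. The function $\psi=\zeta v_i$ belongs to $H_0^1(\Omega)$. Testing \eqref{lin} with $\zeta^2v_i$ shows that, for this $\psi$, the right-hand side equals $\int_\Omega v_i^2|\nabla\zeta|^2$.
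\end{proof}

\begin{proof}[Proof of Proposition \ref{mon}]
We want to show that $\int_{B_R}|\nabla_yv|^2\leq CR^2$. The main point is to control the sign of $W(v)$.

\medskip

{\bf Step 1: the limit as $t\to+\infty$.} Let $\bar u(y)=\lim_{t\to+\infty}u(y,t)$. This function is Lipschitz, and the convergence is locally uniform. Let $D$ be a component of $\{\bar u>0\}$. We claim that there is $\xi\in\R^2$, possibly zero, such that
\begin{equation}\label{hp}
\bar u(y)\geq\bar u(y_0)\qquad\mbox{whenever } y_0\in D\mbox{ and }(y-y_0)\cdot\xi\geq0.
\end{equation}

Apply Lemma \ref{stab} with $\zeta=\eta_R(y)\,\chi(t/R^2)$, where $\chi\in C_c^\infty(0,3)$ equals $1$ on $[1,2]$. The right-hand side is at most $CR^2/\log R$. So there is $t_R\in(R^2,2R^2)$ such that
\[
\sum_{i=1}^2\int_{\Omega\cap\{|y|<\sqrt R,\ |t-t_R|<1\}}v_t^2\,|\nabla(v_i/v_t)|^2\leq\frac{C}{\log R}.
\]
The integrand does not change if $v_t$ is multiplied by a constant. Translate by $t_R$, and normalize $v_t$ to be $1$ at a fixed point of $D\times(-1,1)$. By Harnack's inequality and elliptic estimates, these functions subconverge in $C^1_{loc}(D\times(-1,1))$ to a positive function $\omega$. The translates of $u$ converge in $C^2_{loc}(D\times(-1,1))$ to $\bar u$. In the limit, $\bar u_i/\omega$ is constant for $i=1,2$. That is, $\nabla\bar u=\omega\,\xi$ for a constant vector $\xi$.

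Along a ray from $y_0$ whose direction $e$ satisfies $e\cdot\xi\geq0$, the function $\bar u$ is nondecreasing as long as the ray stays in $D$. Hence the ray never leaves $D$, and \eqref{hp} follows.

\medskip

{\bf Step 2: the vertical flux.} The field $Te_3$ is divergence free. It tends to $0$ uniformly as $t\to-\infty$, by Lemma \ref{AC} in case (B). Let $\eta(y)\geq0$ be Lipschitz with compact support. Integrating $\operatorname{div}(\eta\,Te_3)$ over $\{t<\tau\}$ we get, for almost every $\tau$,
\begin{equation}\label{flux}
\left|\int_{\{t=\tau\}}\eta\left(\tfrac12|\nabla_yv|^2+W(v)-\tfrac12v_t^2\right)dy\right|=\left|\int_{\{t<\tau\}}v_t\,\nabla_yv\cdot\nabla\eta\right|\leq L\mu\int_{\R^2}|\nabla\eta| .
\end{equation}
Note that $\int|\nabla\eta|/\int\eta$ can be made arbitrarily small with $\eta$ supported in any given open half-plane.

\medskip

{\bf Step 3: in case (A), $W(v)\geq0$.} Let $0<s_1<s_2<\sup u$. Let $\gamma$ be smooth and nonincreasing, equal to $1$ on $[0,s_1]$ and to $0$ on $[s_2,+\infty)$. By \eqref{hp}, the set $\{\bar u>s_2\}$ contains a half-plane, and we take $\eta$ supported there. Then $\eta\,\gamma(u)$ has compact support in $\overline\Omega$, while $T=0$ outside $\overline\Omega$. Testing $Te_3$ with this function gives
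\[
0=\int_\Omega\eta\,\gamma'(u)\,u_t\left(\tfrac12|\nabla u|^2-W(u)\right)+\gamma(u)\,u_t\,\nabla_yu\cdot\nabla\eta .
\]
Since $\gamma'(u)\,u_t\leq0$, the change of variables $s=u(y,t)$ yields
\[
0\leq\int_{\R^2}\eta\,dy\int_{s_1}^{s_2}|\gamma'(s)|\,W(s)\,ds+L\mu\int_{\R^2}|\nabla\eta| .
\]
Hence $\int|\gamma'|\,W\geq0$. As $s_1$ and $s_2$ are arbitrary, $W\geq0$ on the range of $u$.

\medskip

{\bf Step 4: in case (B), either $W(v)\geq0$ or $\R^3\setminus\Omega$ lies in a vertical slab.} We have $W\geq0$ in $[0,\mu)$, so we may assume that $W(\mu)<0$. In particular $c>0$.

Now $u$ is nonincreasing in $t$. Let $G$ be the set of $y\in\R^2$ such that $\{y\}\times\R\subset\Omega$. The set $Z=\{\bar u=0\}$ contains $\R^2\setminus G$, which has interior points. By \eqref{hp}, each component of $\R^2\setminus Z$ is an open half-plane. So $Z$ is a strip, a half-plane or the whole plane. If it is a strip we are done. We rule out the other two possibilities.

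Let $Z^\circ$ be the interior of $Z$, and translate $u$ by $\tau e_3$ with $\tau\to+\infty$. In $Z^\circ\times\R$ the translates tend to $0$ locally uniformly. Their gradients tend to $0$ in $L^2_{loc}$, as one sees by testing the equation with $\zeta^2u$. The translates of $\chi_\Omega$ tend pointwise to $\chi_G$. Thus the translates of $T$ converge in $L^1_{loc}(Z^\circ\times\R)$ to
\[
-\left(W(\mu)+\tfrac{c^2}2\,\chi_G\right)\mathrm{Id}.
\]
This tensor is divergence free, so $\chi_G$ is constant almost everywhere in $Z^\circ$. The constant is $0$, because $Z\setminus G$ has interior points.

Take $\eta$ supported in $Z^\circ$, average \eqref{flux} over $\tau\in(j,j+1)$, and let $j\to\infty$. We obtain $|W(\mu)|\int\eta\leq L\mu\int|\nabla\eta|$. This is impossible, since $Z^\circ$ contains a half-plane.

\medskip

{\bf Step 5: conclusion.} By Steps 3 and 4, the negative part of $W(v)$ has integral at most $CR^2$ over $\{|y|<2R,\ |t|<R\}$, for $R\geq1$. Choose $\eta$ equal to $1$ for $|y|<R$ and to $0$ for $|y|>2R$, with $0\le\eta\le1$ and $|\nabla\eta|\leq1/R$. Integrate \eqref{flux} over $\tau\in(-R,R)$. Since $\int_\R v_t^2\,dt\leq L\mu$, we get
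\[
\int_{B_R}|\nabla_yv|^2\leq CR^2 .
\]
Lemma \ref{stab} with $\zeta=\eta_R(x)$, together with \eqref{log}, now shows that $\sigma_1$ and $\sigma_2$ are constant. So $v$ is constant on every line through a point of $\Omega$ with direction $e_i-\sigma_ie_3$. By \eqref{decay} these lines are horizontal. Therefore $u$ depends only on $t$, and since it is monotone, $\Omega$ is a half-space.
\end{proof}

\section{Proof of the main theorems}\label{s:end}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $E=\Omega$ in Theorem \ref{T1} and $E=\R^3\setminus\overline\Omega$ in Theorem \ref{T2}. Consider the convex cone
\[
N=\Big\{e\in\R^3:\ \inf_{x\in E}x\cdot e>-\infty\Big\},
\]
which by hypothesis is not $\{0\}$. Let $e\in N$ be a unit vector. After a rigid motion that takes $e$ to $e_3$, we are in case (A) or (B), and \eqref{growth} holds by \eqref{line}. So Proposition \ref{dich} applies. If $\lambda=+\infty$ for some $e$, then Proposition \ref{mon} gives alternative i).

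Otherwise, for each unit vector $e\in N$ there is a plane $\Pi_e$ orthogonal to $e$ about which $u$ and $E$ are symmetric. Moreover $v$ is strictly decreasing in $\Omega$ as one moves away from $\Pi_e$. The symmetry implies $-e\in N$. Hence $N$ is a linear subspace, of some dimension $k\geq1$, and the orthogonal projection of $E$ onto $N$ is bounded.

Place the origin at the centre of the smallest closed ball of $N$ that contains this projection. Each of the reflections preserves that ball, so all the planes $\Pi_e$ pass through the origin. These reflections generate the orthogonal group of $N$. Writing $x=(x',x'')\in N^\perp\times N$, we conclude that $v$ depends only on $x'$ and $|x''|$. It is nonincreasing in $|x''|$, and strictly decreasing in $\Omega$. Since $E$ is either $\{v>0\}$ or the interior of $\{v=\mu\}$, it is $k$-radial.

Finally, the closed convex hull of $E$ is the intersection of the closed half-spaces that contain $E$. Their normals lie in $N$, so this hull is the product of $N^\perp$ with a closed ball of $N$. As $E$ is open, its convex hull is the interior of this product. This is alternative ii).
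\end{proof}

Corollary \ref{C} follows at once.

\begin{proof}[Proof of Theorem \ref{T3}]
Let $N=\{0\}\times\R^{n-2}$ and let $e\in N$ be a unit vector. Taking $e$ as the vertical direction, we are in case (A) after a translation. Condition \eqref{growth} holds, because $|\nabla u|\leq L$ and $|\Omega\cap\{|y|<R\}|\leq CR^2$. Since $\Omega$ is bounded in the direction $e$, the number $\lambda$ given by Proposition \ref{dich} is finite. The projection of $\Omega$ onto $N$ is bounded, and the argument with the smallest ball used above shows that $\Omega$ is $(n-2)$-radial.
\end{proof}

\end{document}
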